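\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\free}{\mathrm{free}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1.}}

\begin{document}
\title[Partial regularity for supercritical waves]{Partial regularity and scattering for the energy supercritical defocusing wave equation on $\R^{1+3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a partial regularity theorem of Caffarelli--Kohn--Nirenberg type for the equation $u_{tt}-\Delta u+|u|^{p-1}u=0$ on $\R^{1+3}$ in the energy supercritical range $5<p<7$, with no assumption of smallness or symmetry. Smooth compactly supported data give rise to a global weak solution which scatters and is locally H\"older continuous outside a compact set $\Sigma$. Every time slice of $\Sigma$ has finite Hausdorff measure of dimension $\frac{p-5}{p-1}$, and the space-time dimension of $\Sigma$ tends to zero as $p\to5$. A monotonicity formula shows that, at a suitable time, energy can concentrate only in null directions. Such concentration is then removed by a Lorentz transformation.
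\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This article concerns the size of the singular set for large solutions of an energy supercritical wave equation. Section~\ref{ss:bg} introduces the equation and the problem. The results, Theorems~\ref{t:main} and~\ref{t:eps}, are stated in Section~\ref{ss:main} and compared with earlier work in Section~\ref{ss:hist}. An outline of the argument follows in Section~\ref{s:over}.

\subsection{The defocusing wave equation on $\R^{1+3}$}\label{ss:bg}
Consider the initial value problem
\begin{equation}\label{NLW}\tag{NLW}
u_{tt}-\Delta u+|u|^{p-1}u=0,\qquad (u,u_t)|_{t=0}=(u_0,u_1),
\end{equation}
for a real-valued function $u$. Classical solutions conserve the \emph{energy}
\[
E=\int_{\R^3}\tfrac12u_t^2+\tfrac12|\nabla u|^2+\tfrac1{p+1}|u|^{p+1}\,dx .
\]
The scaling $u\mapsto R^au(Rt,Rx)$ preserves the equation and multiplies the energy by $R^{-\kappa}$, where
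\[
a=\frac2{p-1},\qquad \kappa=1-2a=\frac{p-5}{p-1}.
\]
For $p>5$ the energy therefore gives less and less control at small scales, and \eqref{NLW} is called \emph{energy supercritical}.

Global weak solutions exist for every $p$, by work of Segal \cite{Seg} and Strauss \cite{St70}. The \emph{partial regularity problem} asks whether such solutions are locally bounded outside a small closed set. Scaling suggests that a singular point should require energy $R^\kappa$ in a ball of radius $R$. At each time the singular set should then have dimension at most $\kappa$.

\subsection{Statement of the main results}\label{ss:main}
We work with weak solutions obtained by truncating the nonlinearity. The approximating equations have the form
\begin{equation}\label{e:f}
u_{tt}-\Delta u+f(u)=0,
\end{equation}
with potential $F(u)=\int_0^uf$ and energy density $e=\frac12u_t^2+\frac12|\nabla u|^2+F(u)$.

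\begin{definition}[Admissible weak solutions]\label{d:adm}
A smooth odd function $f$ is an \emph{admissible nonlinearity} if it is a constant multiple of $u^3$ for large $u$, and
\begin{equation}\label{e:adm}
0\le3f(u)\le uf'(u)\le7f(u),\qquad f(u)\le u^p\qquad\text{for }u\ge0 .
\end{equation}
Let $f_n$ be admissible nonlinearities converging locally uniformly to $|u|^{p-1}u$, and let $u_n$ be the smooth solutions of the corresponding equations \eqref{e:f} with fixed data $(u_0,u_1)\in C_0^\infty$. If $u_n\to u$ in $L^2_{\rm loc}$, we call $u$ an \emph{admissible weak solution} of \eqref{NLW}.
\end{definition}

The \emph{singular set} $\Sigma$ of $u$ is the complement in $(0,\infty)\times\R^3$ of the largest open set on which $u$ has a locally H\"older continuous representative. We write $\Sigma_t=\{x:(t,x)\in\Sigma\}$, and $\mathcal H^d$ for Hausdorff measure.

\begin{theorem}[Main Theorem]\label{t:main}
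Let $5<p<7$, and let $(u_0,u_1)\in C_0^\infty(\R^3)$ have energy $E$. Then \eqref{NLW} has an admissible weak solution, and every such solution $u$ has the following properties.
\begin{enumerate}
\item The singular set $\Sigma$ is compact, $\mathcal H^{1+\kappa}(\Sigma)<\infty$, and
\[
\mathcal H^\kappa(\Sigma_t)\le C(p)E\qquad\text{for every }t>0 .
\]
\item The Hausdorff dimension of $\Sigma$ is at most $C_0(p-5)$, where $C_0$ is an absolute constant.
\item There is $a'>a$ such that $\|u(t)\|_{L^\infty}=O(t^{-a'})$ as $t\to\infty$. Moreover $u$ scatters: there is a free wave $u^+$ with $\|\nabla_{t,x}(u-u^+)(t)\|_{L^2}\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $p$ is close to $5$, then by (2) the solution is continuous on all of $\R^3$ at every time outside a compact set of measure zero.
\end{remark}

Theorem~\ref{t:main} rests on a local estimate which is uniform in $f$. Define the truncated cones
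\[
\Omega=\{(t,x):-2\le t\le0,\ |x|\le3-t\},\qquad\Omega^+=\Omega\cap\{t\ge-1\}.
\]

\begin{theorem}[$\eps$-regularity]\label{t:eps}
For each $5<p<7$ there is $\eps>0$ with the following property. Let $f$ be admissible, let $z_0=(t_0,x_0)$, and let $u$ be a smooth solution of \eqref{e:f} on $z_0+R\Omega$. Denote by $u^\free$ the free wave with the same data as $u$ on the base of $z_0+R\Omega$. If
\begin{equation}\label{e:hyp}
\int_{|x-x_0|\le5R}e(t_0-2R,x)\,dx\le\eps R^\kappa,\qquad\sup_{z_0+R\Omega^+}|u^\free|\le\eps^{2/3}R^{-a},
\end{equation}
then $|u(z_0)|\le R^{-a}$.
\end{theorem}

\begin{remark}
The energy is assumed small at one scale only, so the solution may be arbitrarily large and fully nonlinear at smaller scales near the base. Some condition on $u^\free$ is necessary, since free waves of small energy can focus.
\end{remark}

\begin{remark}
We do not decide whether $\Sigma$ is empty, nor whether admissible weak solutions are unique. The proof needs $\kappa<\frac13$ in \eqref{e:r}, and does not reach $p=7$.
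\end{remark}

\subsection{Earlier work and context}\label{ss:hist}
We recall what is known about \eqref{NLW}, and then the sources of the method.

\smallskip
\emph{1. Up to the critical exponent.} Global regularity is due to J\"orgens \cite{Jo} for $p<5$. For $p=5$ it was proved by Struwe \cite{Stru} for radial data and by Grillakis \cite{Gr} in general.

\smallskip
\emph{2. Beyond the critical exponent.} Tao \cite{T07} allowed an additional logarithm in the radial case, and Roy \cite{Ro} a small power of a double logarithm in general. Colombo and Haffter \cite{CH} proved regularity for $p=5+\delta$, with $\delta$ depending on the size of the data. For fixed $p>5$ there are results conditional on a bound for the critical Sobolev norm \cite{KV}, and results for special classes of large data; see \cite{DWZ} and its references. In the other direction, Tao \cite{T16} constructed defocusing systems on $\R^{1+3}$ which blow up, for every $p>5$. Blow-up for the real scalar equation has recently been obtained for certain dimensions and exponents \cite{CIP,SWZ}.

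\smallskip
\emph{3. Partial regularity.} The models for Theorem~\ref{t:main} are the theorems of Caffarelli, Kohn and Nirenberg \cite{CKN} for the Navier--Stokes equations and of Chen and Struwe \cite{CS} for the harmonic map flow. Both depend on parabolic smoothing. We know of no earlier analogue for \eqref{NLW} with $p>5$ and general large data.

\smallskip
\emph{4. Time-like and null concentration.} Our strategy comes from the work of Oh and Tataru \cite{OT} on the energy critical Maxwell--Klein--Gordon equation, which builds on that of Sterbenz and Tataru \cite{ST} on wave maps. They combine a monotonicity formula for the energy-momentum tensor with the pigeonhole principle, and then eliminate time-like and null concentration by separate arguments. We also follow them in localizing by excision of the initial data. The use of Lorentz transformations to lower the energy goes back at least to Kenig and Merle \cite{KM}.

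\smallskip
\emph{5. Monotonicity formulae.} Our main formula is an interaction Morawetz identity, a device introduced for the Schr\"odinger equation in \cite{CKSTT}. For the quintic wave equation with an a priori $L^2$ bound, see Dodson \cite{Do} and Dodson and Looi \cite{DL}. We treat the identity as a statement about positive divergence-free tensors, in the spirit of Serre \cite{Ser}. We also use the classical conformal identity \cite{St68}, and Tao's bound \cite{T06} for the long range effect of the nonlinearity in terms of the energy flux.

\section{Overview of the proof}\label{s:over}
\subsection{The descent argument}
Take $z_0=0$ and $R=1$ in Theorem~\ref{t:eps}. The scenario to be excluded is a lump of tiny size and tiny energy, but of huge amplitude, which travels from the base of $\Omega$ to the origin. Fix a small scale $r$, and let $\eps$ be much smaller. There are three ingredients.
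\begin{itemize}
\item[-] (\emph{Positivity}) The energy-momentum tensor is positive semidefinite up to a multiple of $\Box u^2$. Since the nonlinearity is superlinear, \eqref{e:hyp} gives $\int u^2=o(\eps)$. After averaging at scale $r$, the defect of positivity is negligible.
\item[-] (\emph{Monotonicity}) The interaction Morawetz identity then provides a time $t_*$ at which the energy $\mathcal E$ and the momentum $P$ in every ball of radius about $r$ obey $\mathcal E^2-|P|^2\lesssim r\eps^2$. Any concentration at this time is almost null.
\item[-] (\emph{Lorentz boosts}) Near any point just after $t_*$, a boost produces a copy of $\Omega$ of size $r^{3/2}$ with energy $O(r^{1/2}\eps)$. After rescaling, the energy is $O(r^{(1-3\kappa)/2}\eps)$, which is less than $\eps$ when $p<7$.
\end{itemize}
If $|u(0)|>1$, then $u$ must be very large at some point just after $t_*$. Rescaling about that point gives a new counterexample with at most half the $L^\infty$ norm. This cannot be repeated indefinitely.

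Parts (1) and (3) of Theorem~\ref{t:main} follow from Theorem~\ref{t:eps} at small and at large scales, respectively. For part (2) we run a second descent, based on the conformal identity. It is less efficient, but requires no smallness.

\subsection{Structure of the paper}
Section~\ref{s:pre} fixes notation. Section~\ref{s:mono} contains the conservation laws and monotonicity formulae, and Section~\ref{s:null} treats null concentration. Theorems~\ref{t:eps} and~\ref{t:main} are proved in Sections~\ref{s:eps} and~\ref{s:main}.

\section{Preliminaries}\label{s:pre}
\subsection{Notation}
Throughout, $5<p<7$. We put
\[
\beta=\frac p{p+1},\qquad b=\frac{p-2}{p+1}=a+\kappa\beta,
\]
so that $\frac13<a<b<1$, $\beta>\frac56$ and $0<\kappa<\frac13$. Implicit constants are absolute unless stated otherwise, and never depend on $f$.

For $z=(t,x)$ let $\|z\|=|t|+|x|$ and $D_R=\{\|z\|\le R\}$. Closed balls in $\R^3$ are denoted by $B(x,R)$, or by $B_R$ when $x=0$. We fix a smooth cutoff $0\le\chi\le1$ which equals $1$ on $B_{3/2}$ and is supported in $B_2$.

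The \emph{boost with velocity} $v$, $|v|<1$, is the Lorentz boost $L$ with $L(1,0)=\gamma(1,v)$, where $\gamma=(1-|v|^2)^{-1/2}$. Since $D_R$ is the set of points causally between $(-R,0)$ and $(R,0)$, we have
\begin{equation}\label{e:L}
\|L^{\pm1}z\|\le2\gamma\|z\| .
\end{equation}

\subsection{The approximating equations}\label{ss:approx}
For admissible $f$, the potential $F$ is nondecreasing in $|u|$. Integrating \eqref{e:adm} gives
\begin{equation}\label{e:F}
4F\le uf\le8F,\qquad|f|^{1/\beta}\le uf\le8F .
\end{equation}
If $u$ solves \eqref{e:f} and $L$ is a Lorentz transformation, then $R^au(z_0+RL\,\cdot\,)$ solves \eqref{e:f} with the admissible nonlinearity $R^{ap}f(R^{-a}\,\cdot\,)$.

We use J\"orgens' theorem \cite{Jo} in the following form: for admissible $f$, data in $C_0^\infty$ determine a unique smooth solution of \eqref{e:f} on $\R^{1+3}$, which obeys finite speed of propagation. We refer to these as \emph{global solutions}. Translations and boosts preserve this class.

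To construct an admissible weak solution, choose a smooth nonincreasing function $\pi_n$ equal to $7$ near $0$, to $p$ on $[1/n,n]$, and to $3$ on $[2n,\infty)$. Let $f_n$ be the odd function with $f_n(1)=1$ and $uf_n'=\pi_nf_n$ for $u>0$. It is admissible, and equals $u^p$ on $[1/n,n]$. The solutions $u_n$ have energy at most $E$, so a subsequence converges in $L^2_{\rm loc}$. For any sequence as in Definition~\ref{d:adm}, $f_n(u_n)$ is bounded in $L^\infty_tL^{1/\beta}_x$ by \eqref{e:F}, and so it converges to $|u|^{p-1}u$ in $L^1_{\rm loc}$. Hence $u$ solves \eqref{NLW} in the sense of distributions, with energy at most $E$.

\subsection{The representation formula}
For $z=(t,x)$ let $\phi_z(y)=u(t-|y|,x+y)$ be the trace of $u$ on the backward cone from $z$. If $u^\free$ is the free wave with the data of $u$ at a time $t'<t$, then
\begin{equation}\label{e:rep}
u(z)=u^\free(z)-\frac1{4\pi}\int_{|y|\le t-t'}f(\phi_z(y))\,\frac{dy}{|y|}.
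\end{equation}
The measure $dy/|y|$ on the light cone is Lorentz invariant. We write
\[
I_z(\rho,\rho')=\frac1{4\pi}\int_{\rho\le|y|\le\rho'}|f(\phi_z(y))|\,\frac{dy}{|y|},
\]
and note the short range bound
\begin{equation}\label{e:near}
I_z(0,\rho)\le\tfrac12\rho^2\sup_{|y|\le\rho}|\phi_z(y)|^p .
\end{equation}

\section{Conservation laws and monotonicity formulae}\label{s:mono}
We state the results first and prove the two propositions afterwards. Here $u$ is a smooth solution of \eqref{e:f} with admissible $f$. Define the momentum density and the stress tensor by
\[
q=-u_t\nabla u,\qquad T_{jk}=\partial_ju\,\partial_ku+\delta_{jk}\mathcal L,\qquad\mathcal L=\tfrac12u_t^2-\tfrac12|\nabla u|^2-F(u).
\]
Then $|q|\le e$, $|T|\lesssim e$, and
\begin{equation}\label{e:cons}
\partial_te+\partial_jq_j=0,\qquad\partial_tq_j+\partial_kT_{jk}=0 .
\end{equation}
In particular, the energy on any time slice of $z_0+D_R$ is at most the energy on $\{t_0\}\times B(x_0,R)$. Integrating the first identity over a backward cone gives the flux identity
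\begin{equation}\label{e:flux}
\int_{|y|\le\rho'}\tfrac12|\nabla\phi_z|^2+F(\phi_z)\,dy=\int_{B(x,\rho')}e(t-\rho',\cdot)=:\mathcal E .
\end{equation}
By \eqref{e:F} and H\"older's inequality we obtain the long range bound
\begin{equation}\label{e:far}
I_z(\rho,\rho')\lesssim\mathcal E^\beta\Big(\int_{|y|\ge\rho}|y|^{-p-1}dy\Big)^{\frac1{p+1}}\lesssim\mathcal E^\beta\rho^{-b}.
\end{equation}

Fix a smooth function $\varphi\ge0$ of integral one, supported in $D_1$. A bar denotes space-time convolution with $\varphi_r=r^{-4}\varphi(\cdot/r)$.

\begin{proposition}\label{p:int}
Let $0<r\le\frac1{100}$ and $\eps>0$. Suppose that for all $t\in[-1,0]$,
\begin{equation}\label{e:inthyp}
\int_{B_3}e\,dx\le\eps,\qquad\int_{B_3}u^2\,dx\le r^5\eps .
\end{equation}
Then there is $t_*\in[-\frac34,-\frac12]$ such that for every ball $B=B(x_1,5r)$ with $|x_1|\le1$,
\begin{equation}\label{e:mass}
\Big(\int_B\bar e(t_*)\,dx\Big)^2-\Big|\int_B\bar q(t_*)\,dx\Big|^2\le C_1r\eps^2 .
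\end{equation}
Here $C_1\ge2$ is an absolute constant.
\end{proposition}

The second estimate is classical, and is needed only for Theorem~\ref{t:main}(2).

\begin{proposition}\label{p:conf}
For a global solution and every $t\in\R$,
\[
\int\big((t^2+|x|^2)e-2t\,x\cdot q+u^2\big)(t,x)\,dx\lesssim\int|x|^2e(0,x)\,dx .
\]
\end{proposition}

\subsection{Proof of Proposition~\ref{p:int}}\mbox{}

\step{Step 1} We first produce a positive tensor. Let
\[
\Lambda=\tfrac12(\partial_t^2-\Delta)u^2=u_t^2-|\nabla u|^2-uf(u).
\]
By \eqref{e:F},
\begin{equation}\label{e:tr}
\mathcal L=\tfrac12\Lambda+\tfrac12uf-F\ge\tfrac12\Lambda,\qquad\operatorname{tr}T-e=\Lambda+uf-4F\ge\Lambda .
\end{equation}
Moving both derivatives onto $\varphi_r$ and using \eqref{e:inthyp}, we get $|\bar\Lambda|\le\delta:=C\eps$ on $[-\frac34,-\frac12]\times B_2$. We work on this set.

For $(\xi_0,\xi)\in\R^{1+3}$ we have
\begin{equation}\label{e:form}
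e\xi_0^2+2\xi_0\,q\cdot\xi+T(\xi,\xi)=(\xi_0u_t-\xi\cdot\nabla u)^2+(|\xi|^2-\xi_0^2)\mathcal L .
\end{equation}
If $|\xi|\ge|\xi_0|$, the average of this expression against $\varphi_r$ is at least $-\frac12\delta|\xi|^2$, by \eqref{e:tr}. If $|\xi|<|\xi_0|$, we may assume that $\xi_0=1$ and $\xi=(s,0,0)$. Then \eqref{e:form} is at least $\frac12(1+s^2)(u_t^2+(\partial_1u)^2)-2su_t\partial_1u$, which is nonnegative. It follows that the triple
\[
\tilde e=\bar e+\delta,\qquad\bar q,\qquad\tilde T=\bar T+\delta\,\mathrm{Id}
\]
defines a positive semidefinite form on $\R^{1+3}$. It still satisfies \eqref{e:cons}, since $\delta$ is constant. Together with \eqref{e:tr}, this gives
\begin{equation}\label{e:psd}
\tilde T\ge0,\qquad(\bar q\cdot\xi)^2\le\tilde e\,\tilde T(\xi,\xi),\qquad\operatorname{tr}\tilde T\ge\tilde e\ge\bar e\ge0 .
\end{equation}
At each time, $\tilde e$, $\bar q$ and $\tilde T$ are $O(\eps)$ in $L^1(B_2)$.

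\step{Step 2} Let $w(x)=(r^2+|x|^2)^{1/2}$, so that $|\nabla w|\le1$ and $\nabla^2w\ge r^2w^{-3}\,\mathrm{Id}$. Define
\[
M(t)=\iint\chi(x)\chi(y)\,\nabla w(x-y)\cdot\bar q(t,x)\,\tilde e(t,y)\,dx\,dy .
\]
Since $|M|\lesssim\eps^2$, there is $t_*\in[-\frac34,-\frac12]$ with $M'(t_*)\lesssim\eps^2$. We compute $M'$ from \eqref{e:cons}, integrate by parts, and symmetrize in $x$ and $y$. The terms in which a derivative falls on $\chi$ are $O(\eps^2)$. Thus
\[
M'=\iint\chi(x)\chi(y)\,\partial_j\partial_kw(x-y)\,G_{jk}(x,y)\,dx\,dy+O(\eps^2),
\]
where
\[
2G(x,y)=\tilde T(x)\tilde e(y)+\tilde T(y)\tilde e(x)-\bar q(x)\otimes\bar q(y)-\bar q(y)\otimes\bar q(x).
\]
By \eqref{e:psd} and the inequality of arithmetic and geometric means, $G$ is positive semidefinite. The integrand is therefore nonnegative, and we may restrict it to $B\times B$, where $\chi=1$ and $\nabla^2w(x-y)\gtrsim r^{-1}\mathrm{Id}$. At time $t_*$ we obtain
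\[
r\eps^2\gtrsim\iint_{B\times B}\operatorname{tr}G=\int_B\operatorname{tr}\tilde T\int_B\tilde e-\Big|\int_B\bar q\Big|^2 .
\]
By \eqref{e:psd}, this implies \eqref{e:mass}.\qed

\subsection{Proof of Proposition~\ref{p:conf}}
Let $K=(t^2+|x|^2)e-2t\,x\cdot q$ and $Q(t)=\int K+2tuu_t-u^2\,dx$. From \eqref{e:cons} and \eqref{e:tr},
\[
Q'(t)=2t\int e-\operatorname{tr}T+\Lambda\,dx=-2t\int uf-4F\,dx .
\]
Hence $Q(t)\le Q(0)\le\int|x|^2e(0,x)\,dx$. Put $X=tu_t+x\cdot\nabla u$ and $Y=|x|u_t+t\frac x{|x|}\cdot\nabla u$. Then $K=\frac12X^2+\frac12Y^2+Z$, where $Z\ge0$ contains the angular derivatives and the potential. Integrating the cross terms by parts gives
\[
Q=\int\tfrac12(X+2u)^2+\tfrac12Y^2+Z\,dx=\int\tfrac12(X+u)^2+\tfrac12\Big(Y+\frac{tu}{|x|}\Big)^2+Z\,dx .
\]
So $Q$ controls the squared $L^2$ norms of $X+2u$ and $X+u$, and hence those of $u$ and $X$. The first expression also controls $\int Y^2+Z$.\qed

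\section{Elimination of null concentration}\label{s:null}
Both monotonicity formulae show that the energy in certain small balls moves in an almost null direction. We now show that such energy is small in another Lorentz frame.

Let $L$ be the boost with velocity $v$. The vector field
\[
J=\gamma\,(e-v\cdot q,\ q-Tv)
\]
is the image under $L$ of the energy current $(e,q)$ of $u\circ L$. It is divergence free and future causal, and the energy of $u\circ L$ on a horizontal set $S$ equals the flux of $J$ through $LS$. The velocity is chosen as follows.

\begin{lemma}\label{l:boost}
Suppose that $|P|\le\mathcal E$ and $\mathcal E^2-|P|^2\le\mu^2$, with $\mu>0$. Then there is a velocity $v$ such that $\gamma^2=1+|P|^2/\mu^2$ and $\gamma(\mathcal E-v\cdot P)\le\mu$.
\end{lemma}
\begin{proof}
Take $v=P/(\gamma\mu)$. Since $\mathcal E\le\gamma\mu$, we have $\gamma(\mathcal E-v\cdot P)\le\gamma^2\mu-|P|^2/\mu=\mu$.
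\end{proof}

\begin{lemma}\label{l:null1}
Let $u$, $r$, $\eps$ and $t_*$ be as in Proposition~\ref{p:int}, and let $\tau=r^{3/2}/28$. Let $z_1=(t_1,x_1)$ satisfy $|x_1|\le1$ and $t_*+2r\le t_1\le t_*+3r$. Then there is a boost $L$ with $\gamma\le r^{-1/2}$ such that $\tau L\Omega\subset D_{r/2}$, and such that the energy of $u(z_1+L\,\cdot\,)$ on the base of $\tau\Omega$ is at most $(C_1r)^{1/2}\eps$.
\end{lemma}
\begin{proof}
Let $B=B(x_1,5r)$. Apply Lemma~\ref{l:boost} with $\mathcal E=\int_B\bar e(t_*)$, $P=\int_B\bar q(t_*)$ and $\mu^2=C_1r\eps^2$. As $|P|\le\eps$, we have $\gamma^2\le1/r$. By \eqref{e:L}, $\tau LD_7\subset D_{r/2}$. Note that $D_7$ contains both $\Omega$ and its apex $(3,0)$.

The base $S$ of $z_1+\tau L\Omega$ is a space-like section of the solid backward cone with apex $z_1+\tau L(3,0)$. For $(s,y)\in D_r$, the section of this cone at time $t_*-s$ lies below $S$, and is contained in $B(x_1,\frac72r+|s|)\subset B-y$. By the divergence theorem, the flux of $J$ through $S$ is at most
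\[
\int_{B-y}\gamma(e-v\cdot q)(t_*-s,x)\,dx .
\]
Averaging against $\varphi_r(s,y)$ bounds the flux by $\gamma(\mathcal E-v\cdot P)\le\mu$.
\end{proof}

For a global solution of energy at most $E$ and $k\in\mathbb Z$, define
\[
A_k=\{2^k\le\|z\|<2^{k+1}\},\qquad h_k=4^{-k}\int_{|x|\le2^{k+3}}(|x|^2e+u^2)(0,x)\,dx .
\]
By Hardy's inequality,
\begin{equation}\label{e:hsum}
\sum_kh_k\lesssim E .
\end{equation}

\begin{lemma}\label{l:null2}
Suppose that $h_k\le\sigma^3E$ with $0<\sigma\le\frac18$, and let $z_1\in A_k$. Then there are a boost $L$ with $\gamma\le\sigma^{-1/2}$, and a global solution $\tilde u$ of energy $O(\sigma^{1/2}E)$, such that $\tilde u(\zeta)=u(z_1+L\zeta)$ whenever $\|L\zeta\|\le\sigma2^k$.
\end{lemma}
\begin{proof}
Multiply the data of $u$ at $t=0$ by $\chi(2^{-k-2}x)$. This leaves the solution unchanged in $D_{2^{k+2}}$. For the new solution, the right-hand side in Proposition~\ref{p:conf} is $O(4^kh_k)$. On $B=B(x_1,\sigma2^{k+1})$ we have $t_1^2+|x|^2\approx4^k$, and the field $V(x)=2t_1x/(t_1^2+|x|^2)$ obeys $|V|\le1$ and $|V(x)-V(x_1)|\lesssim\sigma$. Therefore, at time $t_1$,
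\[
\int_Be-V(x_1)\cdot q\,dx\lesssim h_k+\sigma E\lesssim\sigma E,\qquad(\sigma2^k)^{-2}\int_Bu^2\,dx\lesssim\sigma^{-2}h_k\le\sigma E .
\]
Now multiply the data of $u$ at time $t_1$ by $\chi((x-x_1)/(\sigma2^k))$. Let $u'$ be the resulting global solution, with energy $\mathcal E$ and momentum $P$. It agrees with $u$ on $z_1+D_{\sigma2^k}$. The density $e-V(x_1)\cdot q$ is the sum of $F(u)$ and a nonnegative quadratic form in $\nabla_{t,x}u$. The two bounds above thus give $\mathcal E-|P|\lesssim\sigma E$ and $\mathcal E\lesssim E$. Apply Lemma~\ref{l:boost} with $\mu^2=C\sigma E^2$ and $C$ large, and set $\tilde u=u'(z_1+L\,\cdot\,)$. Its energy is $\gamma(\mathcal E-v\cdot P)\le\mu$.
\end{proof}

\section{Proof of the $\eps$-regularity theorem}\label{s:eps}
By translation and scaling, let $z_0=0$ and $R=1$. With $\tau=r^{3/2}/28$, fix $r\le\frac1{100}$ so small that
\begin{equation}\label{e:r}
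(C_1r)^{1/2}\tau^{-\kappa}\le1,\qquad\tau^a\le\tfrac12 .
\end{equation}
This is possible because $\kappa<\frac13$. The number $\eps$ will be small depending on $r$ and $p$.

Call $u$ a \emph{counterexample} if it is a smooth solution on $\Omega$, for some admissible $f$, which satisfies \eqref{e:hyp} but has $|u(0)|>1$. Suppose that $u$ is one. Its energy is at most $\eps$ on every time slice of $\Omega$.

\step{Step 1: The $L^2$ norm} By \eqref{e:F} and H\"older's inequality, $f(u)$ is $O(\eps^\beta)$ in $L^1$ on each time slice of $\Omega$. Integrating \eqref{e:rep} in $x$, we find for $-1\le t\le0$ that
\[
\|u(t)\|_{L^1(B_3)}\lesssim\eps^{2/3}+\eps^\beta\lesssim\eps^{2/3}.
\]
The Sobolev--Poincar\'e inequality gives $\|u(t)\|_{L^6(B_3)}\lesssim\eps^{1/2}$. Hence
\[
\|u(t)\|_{L^2(B_3)}^2\le\|u(t)\|_{L^1(B_3)}^{4/5}\|u(t)\|_{L^6(B_3)}^{6/5}\lesssim\eps^{17/15}.
\]
For small $\eps$ this is at most $r^5\eps$. So Proposition~\ref{p:int} applies, and provides a time $t_*$.

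\step{Step 2: Pointwise concentration} Let $\Gamma=\{|x|\le-t\}$. We claim that
\begin{equation}\label{e:z1}
|u(z_1)|>\tau^{-a}\quad\text{for some }z_1\in\Gamma\text{ with }t_*+2r\le t_1\le t_*+3r .
\end{equation}
Suppose not, and put $\rho=\min(r,\tau^{ap/2})$. Consider $z\in\Gamma$ with $t\ge t_*+3r$, and assume that $|u|\le\tau^{-a}$ on the part of $\Gamma$ between the times $t-\rho$ and $t$. By \eqref{e:rep}, \eqref{e:near} and \eqref{e:far},
\[
|u(z)|\le\eps^{2/3}+C\eps^\beta\rho^{-b}+\tfrac12\rho^2\tau^{-ap}\le1
\]
for small $\eps$. Since $\tau^{-a}\ge2$, a continuity argument in $t$ shows that $|u|\le1$ on $\Gamma\cap\{t\ge t_*+3r\}$. This contradicts $|u(0)|>1$.

\step{Step 3: Rescaling} Let $L$ be given by Lemma~\ref{l:null1} at $z_1$, and define
\[
u'(\zeta)=\tau^au(z_1+\tau L\zeta),\qquad\zeta\in\Omega .
\]
The set $\Omega'=z_1+\tau L\Omega$ lies in $\Omega^+$. By \eqref{e:z1}, $|u'(0)|>1$. By Lemma~\ref{l:null1} and \eqref{e:r}, the energy of $u'$ on the base of $\Omega$ is at most $\eps$.

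It remains to check the second condition in \eqref{e:hyp}. Let $\zeta\in\Omega^+$ and $z=z_1+\tau L\zeta$. We compare \eqref{e:rep} for $u$ with \eqref{e:rep} for $u'$. By Lorentz invariance, $\tau^{-a}(u')^\free(\zeta)$ differs from $u^\free(z)$ by the integral over the part of the backward cone from $z$ which lies in $\Omega\setminus\Omega'$. On that part $\|L^{-1}(-|y|,y)\|\ge2\tau$, so $|y|\ge\frac12\tau r^{1/2}$ by \eqref{e:L}. Using \eqref{e:far} and $\beta>\frac23$, we get
\[
|(u')^\free(\zeta)|\le\tau^a\big(\eps^{2/3}+C\eps^\beta(\tau r^{1/2})^{-b}\big)\le\eps^{2/3}
\]
for small $\eps$.

\step{Step 4: Conclusion} We have shown that $u'$ is again a counterexample, and $\sup_\Omega|u'|\le\frac12\sup_\Omega|u|$. The function $u$ is smooth, hence bounded on $\Omega$. After finitely many repetitions we reach a counterexample which is bounded by $1$, which is absurd.\qed

\section{Proof of partial regularity and scattering}\label{s:main}
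Existence was shown in Section~\ref{ss:approx}. Let $u_n\to u$ be as in Definition~\ref{d:adm}, and let $e_n$ be the energy density of $u_n$. Let $u^\lin$ be the free wave with data $(u_0,u_1)$, so that $|u^\lin|\le C(1+|t|)^{-1}$. Constants may now depend on the data, but not on $n$. The constants $\eta$ and $N$ below are independent of the data.

\subsection{From boundedness to continuity}
\begin{lemma}\label{l:hold}
If a subsequence of $u_n$ is uniformly bounded in a neighborhood of $z_0$, where $t_0>0$, then $z_0\notin\Sigma$.
\end{lemma}
\begin{proof}
It suffices to prove a uniform H\"older bound for this subsequence near $z_0$. We drop the index $n$. Let $z,z'$ be close to $z_0$, and let $h=\|z-z'\|$.

The values $\phi_z(y)$ and $\phi_{z'}(y+x-x')$ are taken at the same point of space, at times which differ by at most $h$. Their $L^1$ distance on a bounded set is thus controlled by the integral of $|u_t|$ over a set of measure $O(h)$, and so is $O(h^{1/2})$. By \eqref{e:flux}, translating $\phi_{z'}$ changes it by $O(h)$ in $L^2$. Therefore
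\[
\|\phi_z-\phi_{z'}\|_{L^1(B_{t_0+1})}\lesssim h^{1/2}.
\]
For $m\ge1$ put $g(u)=f(\max(-m,\min(u,m)))$. By \eqref{e:adm} and \eqref{e:F}, we have $|g|\le m^p$ and $|f-g|\le8F/m$, and $g$ is Lipschitz with constant $7m^{p-1}$. Apply \eqref{e:rep} with $t'=0$ at $z$ and at $z'$. For $|y|\le\rho$ we use \eqref{e:near}. For $|y|\ge\rho$ we replace $f$ by $g$ and bound the error by \eqref{e:flux}. The two domains of integration differ by a set of measure $O(h)$. Altogether,
\[
|u(z)-u(z')|\lesssim h+\rho^2+\rho^{-1}\big(m^{-1}+m^{p-1}h^{1/2}+m^ph\big).
\]
With $\rho=h^{1/(6p)}$ and $m=\rho^{-3}$, the right-hand side is $O(h^{1/(3p)})$.
\end{proof}

\subsection{Small and large times}
By \eqref{e:rep}, \eqref{e:near} and a continuity argument, the $u_n$ are uniformly bounded for small $t$. For large $t_0$, apply Theorem~\ref{t:eps} with $R=t_0/2$. Then $u^\free=u^\lin$, and \eqref{e:hyp} holds because $\kappa>0$ and $a<1$. Thus $|u_n|\le(t/2)^{-a}$ for all large $t$, uniformly in $n$. By Lemma~\ref{l:hold} and finite speed of propagation, $\Sigma$ is compact.

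Inserting this bound in \eqref{e:rep}, and using \eqref{e:near} and \eqref{e:far}, we get
\[
|u_n(t,x)|\lesssim t^{-1}+\rho^{-b}+\rho^2t^{-a-2}\qquad\text{for large }t\text{ and }\rho\le t/2 .
\]
The choice $\rho=t^{(a+2)/(b+2)}$ gives $|u|\lesssim t^{-a'}$ with $a'=b\frac{a+2}{b+2}$. Since $b>a$, we have $a'>a$. Consequently
\[
\big\||u(t)|^p\big\|_{L^2}\le\|u(t)\|_{L^\infty}^{(p-1)/2}\|u(t)\|_{L^{p+1}}^{(p+1)/2}\lesssim t^{-a'/a}.
\]
This is integrable at infinity, so $u$ scatters by Duhamel's formula. Part (3) is proved.

\subsection{Concentration of energy at singular points}
For $t_0>0$ put $\theta_n(R)=R^{-\kappa}\int_{B(x_0,R)}e_n(t_0,x)\,dx$.

\begin{lemma}\label{l:dens}
There is $\eta=\eta(p)>0$ such that if $z_0\in\Sigma$, then along every subsequence
\[
\limsup_{R\to0}\ \limsup_{n\to\infty}\ \theta_n(R)>\eta .
\]
\end{lemma}
\begin{proof}
Suppose that this fails along some subsequence. Let $3R<t_0$ and $z_1\in z_0+D_R$. We verify \eqref{e:hyp} for $u_n$ on $z_1+R\Omega$. The base of this set lies in $z_0+D_{8R}$, so its energy is at most $(8R)^\kappa\theta_n(8R)$.

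Let $z\in z_1+R\Omega^+$. By \eqref{e:rep}, $|u_n^\free(z)|\le|u^\lin(z)|+I_z(R,t)$. For $j\ge0$, the backward cone from $z$ of height $2^{j+1}R$ lies in $z_0+D_{10\cdot2^jR}$. Applying \eqref{e:far} on each dyadic piece and using $b=a+\kappa\beta$, we find
\[
R^a|u_n^\free(z)|\le R^a\|u^\lin\|_{L^\infty}+C\sum_{j\ge0}2^{-ja}\,\theta_n(10\cdot2^jR)^\beta,
\]
with $C$ absolute. We have $\theta_n(R)\le ER^{-\kappa}$, and $\limsup_n\theta_n(R)$ is bounded in $R$. So we may let $n\to\infty$ and then $R\to0$ inside the sum. The upper limit of the right-hand side is at most $C'\eta^\beta$, with $C'$ absolute.

If $\eta$ is small in terms of $\eps$, then \eqref{e:hyp} holds for some $R$, all large $n$ and all $z_1\in z_0+D_R$. By Theorem~\ref{t:eps} and Lemma~\ref{l:hold}, $z_0\notin\Sigma$.
\end{proof}

We recall a standard consequence of Vitali's covering lemma \cite[Theorem 6.9]{Ma}. If $\mu$ is a Radon measure whose upper $d$-density is at least $\eta$ at each point of a set $S$, then $\mathcal H^d(S)\lesssim\eta^{-1}\mu(S)$.

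Fix $t_0$, and pass to a subsequence for which $e_n(t_0)\,dx$ converges weakly to a measure $\mu$. Its mass is at most $E$. By Lemma~\ref{l:dens}, the upper $\kappa$-density of $\mu$ is $\gtrsim\eta$ on $\Sigma_{t_0}$. Hence $\mathcal H^\kappa(\Sigma_{t_0})\le C(p)E$.

Next, pass to a subsequence for which $e_n\,dt\,dx$ converges weakly. The local energy inequality gives
\[
\int_{B(x_0,R)}e_n(t_0,x)\,dx\le\frac1R\iint_{z_0+D_{3R}}e_n\,dt\,dx .
\]
So the limit measure has upper $(1+\kappa)$-density $\gtrsim\eta$ on $\Sigma$, and $\mathcal H^{1+\kappa}(\Sigma)<\infty$. Part (1) is proved.

\subsection{The space-time dimension of the singular set}
In this subsection, a \emph{weight} is a nonzero positive measure $\nu$ on $\R^{1+3}$ with bounded, compactly supported density. Its total mass is denoted by $|\nu|$. We first find a point from which a given weight is visible at many scales.

\begin{lemma}\label{l:scales}
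For each $\ell\ge1$ there is $c_\ell>0$ with the following property. Given a weight $\nu$, there are a point $z_0$ and disjoint finite sets $\mathcal K_1,\dots,\mathcal K_\ell\subset\mathbb Z$ such that $\sum_{k\in\mathcal K_i}\nu(z_0+A_k)\ge c_\ell|\nu|$ for each $i$. Moreover, for every $k\in\bigcup_i\mathcal K_i$, some translate of $D_{2^k}$ has measure at least $c_\ell|\nu|$.
\end{lemma}
\begin{proof}
Cover $D_8$ by $m$ translates of $D_1$, and let $\nu_0=\nu$. Given $\nu_i$, choose $r_i$ by continuity so that $\max_z\nu_i(z+D_{r_i})=|\nu_i|/(2m)$. Let $\nu_{i+1}$ be the restriction of $\nu_i$ to a maximizing translate. Finally, take $z_0\in\operatorname{supp}\nu_{\ell+1}$.

For $1\le i\le\ell$, the measure $\nu_i$ is supported in $z_0+D_{2r_{i-1}}$, while $\nu_i(z_0+D_{8r_i})\le\frac12|\nu_i|$. So the shell
\[
\{z:8r_i<\|z-z_0\|\le2r_{i-1}\}
\]
has measure at least $\frac12(2m)^{-i}|\nu|$. Consecutive shells are separated by a factor of $4$, so no set $z_0+A_k$ meets two of them. Let $\mathcal K_i$ consist of those $k$ for which $z_0+A_k$ meets the $i$-th shell. For such $k$ we have $2^k\ge r_i$. The lemma follows with $c_\ell=(2m)^{-\ell-1}$.
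\end{proof}

\begin{lemma}\label{l:iter}
There is an absolute constant $N\ge8$ with the following property. Let $0<d\le4$, and let $\lambda>0$ be small depending on $d$ and a constant $C_2$. Let $\nu$ be a weight of mass one with $\nu(z+D_\rho)\le C_2\rho^d$ for all $z$ and $\rho$, and let $U$ be a global solution of energy at most $E$. Then there are $z_*\in\operatorname{supp}\nu$, a Lorentz transformation $L$ with $\|L^{\pm1}\|\le\lambda^{-2}$, and a global solution $\tilde U$ of energy at most $\lambda^{1/4}E$, such that
\[
\tilde U=U(z_*+L\,\cdot\,)\quad\text{on }D_\varrho,\qquad\varrho=\lambda^{N/d}.
\]
\end{lemma}
\begin{proof}
Fix an absolute constant $\sigma_0\le\frac18$ so small that, for $\sigma\le\sigma_0$, the solution produced by Lemma~\ref{l:null2} has energy at most $\sigma^{1/4}E$. By \eqref{e:L}, the corresponding boost and its inverse have norm at most $\sigma^{-1}$. Fix $\ell$ so large that the sum in \eqref{e:hsum} is at most $\ell\sigma_0^3E$. We assume $\lambda\le\sigma_0$.

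\step{Step 1: One reduction} Apply Lemma~\ref{l:scales} and translate $z_0$ to the origin. By the pigeonhole principle, $\sum_{k\in\mathcal K_i}h_k\le\sigma_0^3E$ for some $i$. Hence there is $k\in\mathcal K_i$ with $\nu(A_k)>0$ such that
\[
h_k\le(\sigma')^3E,\qquad\text{where }(\sigma')^3=\sigma_0^3\,\frac{\nu(A_k)}{\sum_{j\in\mathcal K_i}\nu(A_j)} .
\]
Put $\sigma=\max(\sigma',\lambda)$. Cover $A_k$ by $O(\sigma^{-4})$ sets $z_1+D_{\sigma2^{k-1}}$ with $z_1\in A_k$, and select one of largest measure. Apply Lemma~\ref{l:null2} at its center. We replace $U$ by the resulting solution and $E$ by $\sigma^{1/4}E$. We replace $\nu$ by its restriction to the selected set, written in the new coordinates.

If $\sigma=\sigma'$, the new weight has mass $\gtrsim\sigma^7|\nu|$. This is at least $\sigma^{N_0}|\nu|$ for an absolute constant $N_0$. In all cases the old and new solutions agree within distance $\sigma2^{k-1}$ of the support of the new weight, measured in the old coordinates.

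\step{Step 2: Iteration} Repeat Step 1 until the product of the numbers $\sigma$ is at most $\lambda$. The product is then at least $\lambda^2$. This gives the bounds on the energy and on the composition $L$ of the boosts.

Before each reduction, all previous ones had $\sigma=\sigma'$, and the product of these numbers exceeds $\lambda$. So the current weight has mass at least $\lambda^{N_0}$, and the current coordinates distort distances by at most $\lambda^{-1}$. The last assertion of Lemma~\ref{l:scales} and the growth bound on the original weight give $C_2(2^k/\lambda)^d\ge c_\ell\lambda^{N_0}$. Thus each radius of agreement $\sigma2^{k-1}$ is at least $c\lambda^{2+N_0/d}$, where $c=c(d,C_2)$. In the final coordinates it is at least $c\lambda^{4+N_0/d}$.

Take for $z_*$ a point in the support of the final weight, written in the original coordinates, and translate $\tilde U$ accordingly. Since $d\le4$, the lemma holds with $N=N_0+17$.
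\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{t:main}]
Suppose that $\dim\Sigma>d>24N\kappa$. By Frostman's lemma \cite[Theorem 8.8]{Ma}, $\Sigma$ carries a probability measure with growth $C_2\rho^d$. Let $\lambda$ be small, and put $\varrho=\lambda^{N/d}$ and $\tau=\varrho^6$. Note that $\varrho\le\lambda^2$. Convolve the measure with $\varphi_{\varrho^2/8}$, which preserves the growth bound. Now apply Lemma~\ref{l:iter} to $U=u_n$. We obtain $L_n$, $\tilde u_n$, and a point $z_n$ within distance $\varrho^2/8$ of $\Sigma$.

We check \eqref{e:hyp} for $\tilde u_n$ on $\zeta_0+\tau\Omega$, for any $\zeta_0\in D_{\varrho/4}$. The rescaled energy is at most
\[
\mathcal E_\lambda:=\lambda^{1/4}E\,\tau^{-\kappa}=\lambda^{1/4-6N\kappa/d}E,
\]
which tends to zero with $\lambda$.

Next let $\zeta\in\zeta_0+\tau\Omega^+$. By \eqref{e:rep}, $\tilde u_n^\free(\zeta)$ differs from $u^\lin(z_n+L_n\zeta)$ by an integral over part of the backward cone. In the new coordinates, $|y|\ge\tau$ on that part. The portion with $|y|\le\varrho/4$ lies in $D_\varrho$, and there we apply \eqref{e:far} to $\tilde u_n$. On the rest, $|y|\ge\varrho^2/4$ in the original coordinates, and there we apply \eqref{e:far} to $u_n$. Hence
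\[
\tau^a|\tilde u_n^\free(\zeta)|\lesssim\tau^a\|u^\lin\|_{L^\infty}+\mathcal E_\lambda^\beta+E^\beta\varrho^{6a-2b}.
\]
This also tends to zero with $\lambda$, because $6a>2>2b$.

Fix $\lambda$ so small that Theorem~\ref{t:eps} applies for all $n$. Then $|\tilde u_n|\le\tau^{-a}$ on $D_{\varrho/4}$, so $|u_n|\le\tau^{-a}$ on $z_n+D_{\varrho^2/4}$. Since $\Sigma$ is compact, a subsequence of $u_n$ is uniformly bounded near some point of $\Sigma$. This contradicts Lemma~\ref{l:hold}. Therefore
\[
\dim\Sigma\le24N\kappa\le6N(p-5),
\]
which is part (2).
\end{proof}

\end{document}
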